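# Self-adjoint pulsation operators and the ergoregion instability of stationary self-gravitating fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that the linear perturbations of a stationary, horizonless, asymptotically flat solution of the Einstein-Yang-Mills-Higgs equations are generated by an operator which is self-adjoint with respect to the canonical energy. The background may rotate, and no reflection symmetry is required. The energy has finitely many negative squares, for each azimuthal number if there is an ergoregion. Their number equals the number of growing modes plus the number of real-frequency modes of non-positive type. A local, gauge-invariant wave equation for the curvature excludes the latter at high frequencies. It follows that an axisymmetric background with an ergoregion, whose Killing fields have a timelike span, has exponentially growing modes of the fully coupled equations for every large azimuthal number.

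## I. INTRODUCTION

Perturbation theory is the main tool for deciding whether a relativistic equilibrium can occur in nature. Rotating boson stars are a case in point. Numerical solutions develop ergoregions [1], and they are then commonly regarded as unstable. To settle such questions rigorously, one would like the perturbations of the metric and the matter to be governed by a self-adjoint operator.

For *static* backgrounds, Sarbach, Heusler and Brodbeck [2] derived a constrained wave equation for the extrinsic curvature and the matter momenta, with a formally self-adjoint spatial part. In the general static case their amplitudes remain subject to reparametrizations of time, and the solvability of their lapse equation was left open for Higgs fields. They also posed the problem of extending the formulation to *stationary* backgrounds, with a view to rapidly rotating configurations.

Later progress rests on the canonical energy [3]. Prabhu and Wald for vacuum black holes, and Prabhu, Schiffrin and Wald for fluid stars [4], obtained self-adjoint wave equations and proved exponential growth for a class of negative-energy perturbations. Their method needs a $t$ or $t$-$\phi$ reflection of the background and, if it rotates, axisymmetric perturbations. It therefore does not reach the ergoregion instability, which is non-axisymmetric.

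Friedman discovered that instability for test fields [5]. Moschidis proved unbounded growth of the local energy for scalar test fields, under a unique continuation hypothesis [6]. Gravitational perturbations with negative energy were constructed for ergoregions of anti-de Sitter black holes in Ref. [7]. Growing modes have been computed for test fields on boson stars [8] and, numerically, for metric perturbations of fluid stars [9]. We know of no earlier proof of the exponential ergoregion instability for the coupled Einstein-matter equations.

Here we extend the self-adjoint formulation to stationary, horizonless Einstein-Yang-Mills-Higgs (EYMH) backgrounds and use it to give such a proof. The underlying operator theory is due to Pontryagin [10], and it has been applied to field equations on fixed backgrounds in Refs. [11].

The plan is as follows. In Section II we construct the pulsation operator and count its unstable modes. In Section III we specialize to static backgrounds. In Section IV we derive a gauge-invariant equation for the curvature and rule out non-radiating modes of high frequency. The ergoregion instability is established in Section V. Appendix A contains a uniqueness theorem at infinity.

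## II. THE CONSTRUCTION OF THE PULSATION OPERATOR

We want to write the linearized equations as
$$
i\,\partial_t v=Hv, \tag{1}
$$
where $v$ is gauge-invariant and $H$ is self-adjoint.

The gyroscopic oscillator $\ddot z+2is\dot z-z=0$ shows what to expect. Its frequencies are $\omega=s\pm\sqrt{s^2-1}$. For $0<s<1$ the number $\omega^2$ is not real, so no formulation can be self-adjoint in a positive definite product. However, the energy $|\dot z|^2-|z|^2$ is conserved and has one negative square. This square belongs to a growing mode if $s<1$, and to an oscillation of negative energy if $s>1$.

We therefore proceed in three steps:

1. The evolution is defined on the solutions of the constraints, modulo gauge transformations.
2. The energy is shown to be positive on a subspace of finite codimension.
3. The eigenvectors of $H$ are identified with mode solutions.

### A. The background

The Lagrangian is $R-\frac14|F|^2-\frac12|D\Phi|^2-V(\Phi)$. The gauge group is compact, and $\Phi$ lies in an orthogonal representation. The potential is smooth and invariant, with $V(0)=0$, $V'(0)=0$ and mass matrix $\mu^2=V''(0)$. The gauge field or the Higgs field may be absent.

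Let $T$ be an antisymmetric matrix, possibly zero, which commutes with the gauge group and generates a symmetry of $V$. We consider smooth solutions on $\mathbb R\times\Sigma$,
$$
g=-\alpha^2dt^2+\bar g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad \xi\equiv\partial_t=\alpha n+\beta ,
$$
with $\alpha>0$ and the following properties.

**(A1)** The Riemannian manifold $\Sigma$ is connected and has no boundary. It is the union of a compact set and one Euclidean end. The fields $g$, $A$ and $e^{-tT}\Phi$ do not depend on $t$.

**(A2)** In the end, $\alpha-1$ and $\bar g_{ij}-\delta_{ij}$ are $O(r^{-1})$, while $\beta$, $A$ and $\Phi$ are $O(r^{-2})$. Each spatial derivative gains a factor $1/r$.

**(A3)** The matrix $\mu^2+T^2$ is positive definite. For a boson star this says that its frequency lies below the mass of the field.

**(A4)** Either (a) $\xi$ is timelike everywhere, or (b) the background is axisymmetric and the span of $\xi$ and the axial Killing field $\psi$ contains a timelike vector at every point.

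In case (b), $\psi$ is tangent to $\Sigma$ and generates an effective circle action. This action is lifted to the matter fields by gauge and internal transformations commuting with $T$. Condition (b) holds whenever $\beta$ is parallel to $\psi$, as for the boson stars of Refs. [1].

We extend $r$ to a smooth invariant function $r\ge1$ on $\Sigma$. Since the condition $|\beta+\Omega\psi|<\alpha$ is convex in $\Omega$, a partition of unity gives an invariant, compactly supported function $\Omega$ with
$$
\beta=\beta_0-\Omega\psi,\qquad \sup|\beta_0|/\alpha<1 . \tag{2}
$$

Perturbations are complexified. Higgs perturbations are multiplied by $e^{-tT}$, so that the linearized equations have time-independent coefficients. In case (b), a subscript $m$ denotes the sector in which $\pounds_\psi=im$. In case (a) we put $\psi=0$ and $m=0$, and there is just one sector.

We write $\nabla$ and $\Delta$ for the spatial gauge-covariant derivative and Laplacian. On the support of $\Omega$, the operator $\nabla_\psi$ acts algebraically in each sector. Hence, up to first-order terms, *the spatial part of the wave operator is uniformly elliptic in each sector*: it equals $\Delta-\alpha^{-2}\nabla_{\beta_0}^2$.

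### B. The linearized ADM equations

Let $\mathbf q=(h,a,\varphi)$ be the perturbations of $\bar g$, of the spatial gauge potential and of $\Phi$. Let $\mathbf p=(p,e,\varpi)$ be the perturbations of the conjugate momenta, divided by $\sqrt{\bar g}$. For $v=(\mathbf q,\mathbf p)$ we define
$$
\|v\|^2=\|\mathbf p\|_2^2+\|\nabla\mathbf q\|_2^2+\|r^{-1}\mathbf q\|_2^2+\|\varphi\|_2^2,\qquad
|v|_w=\|r^{-2}\mathbf q\|_2+\|r^{-1}\varphi\|_2 .
$$
Let $\mathcal X$ be the Hilbert space with norm $\|v\|$. For $k=1,2$, let $W^k$ be the completion of $C_c^\infty$ in the norm $\sum_{j\le k}\|r^{j-k}\nabla^jf\|_2$. The dual of $W^1$ is $W^{-1}$.

The linearized equations have the Hamiltonian form
$$
\dot v=J(\mathbb Ev+C^\dagger\nu),\qquad Cv=0 . \tag{3}
$$
Here $J$ is the symplectic matrix, and $\nu$ comprises the perturbed lapse, shift and electric potential. The operator $\mathbb E$ is the Hessian of the ADM Hamiltonian, including the term which generates $e^{-tT}$. The linearized Hamilton, momentum and Gauss constraints are
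$$
Cv=\big(\Delta\,{\rm tr}\,h-{\rm div\,div}\,h,\ -2\,{\rm div}\,p,\ -{\rm div}\,e\big)+O(r^{-2})(\mathbf p,\nabla\mathbf q,\varphi)+O(r^{-3})\mathbf q . \tag{4}
$$
We put $\mathcal C=\ker C\subset\mathcal X$.

The canonical energy is the bounded Hermitian form $\mathcal E(v,v')=\frac12\langle v,\mathbb Ev'\rangle$, and we write $\mathcal E(v)=\mathcal E(v,v)$. Expanding the Hamiltonian to second order gives, for $v\in\mathcal C$,
$$
\mathcal E(v)=\int_\Sigma\Big\{\alpha\,\varepsilon+{\rm Re}\langle\mathbf p,\nabla_\beta\mathbf q\rangle+\tfrac12\langle\varphi,\mu^2\varphi\rangle-{\rm Re}\langle\varpi,T\varphi\rangle\Big\}+O(\|v\|\,|v|_w), \tag{5}
$$
where
$$
\begin{aligned}
\varepsilon={}&|p|^2-\tfrac12|{\rm tr}\,p|^2+\tfrac14|\nabla h|^2-\tfrac14|\nabla{\rm tr}\,h|^2-\tfrac12|{\rm div}\,h|^2+\tfrac12{\rm Re}\langle{\rm div}\,h,\nabla{\rm tr}\,h\rangle\\
&+\tfrac12\big(|e|^2+|\nabla a|^2-|{\rm div}\,a|^2+|\varpi|^2+|\nabla\varphi|^2\big).
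\end{aligned}
$$
The term $e^j\beta^i\nabla_ja_i$ has been removed by a partial integration and the Gauss constraint. By (A2), each omitted term has the form $O(r^{-2})\,\mathbf q\cdot(\mathbf p,\nabla\mathbf q,\varphi)$, $O(r^{-3})\,\mathbf q\cdot\mathbf q$ or $O(r^{-1})\,\varphi\cdot\varphi$. This gives the stated error.

A gauge parameter $\zeta=(f,X,\chi)$ consists of a normal displacement, a tangential displacement and an internal transformation. It changes $v$ by $G\zeta=JC^\dagger\zeta$. The map $G:W^2\to\mathcal C$ is bounded, and its leading terms are
$$
h=\pounds_X\bar g,\qquad p=\nabla\nabla f-\bar g\,\Delta f,\qquad a=\nabla\chi .
$$

Two Fredholm properties are needed. The first concerns
$$
\Gamma v=\big({\rm tr}\,p,\ {\rm div}\,h-\tfrac12\nabla{\rm tr}\,h,\ {\rm div}\,a\big). \tag{6}
$$
The operator $\Gamma G:W^2\to L^2$ is a compact perturbation of $(-2\Delta,\Delta,\Delta)$. The Laplacian is Fredholm between these spaces, which correspond to the non-exceptional weight $1/2$ of Ref. [12]. Thus $\Gamma G$ is Fredholm, and $\mathcal G\equiv GW^2$ is closed.

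Secondly, $C:\mathcal X\to W^{-1}$ has closed range. To see this, insert $(h,p,e)=(f\bar g,\pounds_X\bar g,\nabla\chi)$ into Eq. (4). Up to compact terms, the result is the operator $(2\Delta f,-2\,{\rm div}\pounds_X\bar g,-\Delta\chi)$ from $W^1$ to $W^{-1}$. It is Fredholm by the Hardy and Korn inequalities. Consequently,
$$
{\rm dist}(v,\mathcal C)\le{\rm const}\,\|Cv\|_{W^{-1}},\qquad \text{and the annihilator of }\mathcal C\text{ is }C^\dagger W^1 . \tag{7}
$$

### C. The gauge-invariant phase space

The phase space is the Hilbert space $\mathcal R=\mathcal C/\mathcal G$.

The energy is well defined on $\mathcal R$. Indeed, a time-independent, compactly supported gauge transformation solves Eq. (3) with $\dot v=0$. Thus $\mathbb EG\zeta=-C^\dagger\nu$ for a compactly supported $\nu$, and $\mathcal E(G\zeta,v)=0$ for $v\in\mathcal C$. This extends to all $\zeta\in W^2$ by density.

To define the evolution, let $u=(\delta g,\delta A,\delta\Phi)$, and let $u_\zeta$ denote a pure gauge perturbation. We use the wave gauge
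$$
\mathcal Bu\equiv\big(D^\mu\delta g_{\mu\nu}-\tfrac12D_\nu\,\delta g^\mu{}_\mu,\ D^\mu\delta A_\mu\big)=0 .
$$
In this gauge the field equations reduce to a system of wave equations, $\mathcal Du=0$. Its solutions satisfy $\mathcal Bu=0$ if this condition and the constraints hold initially [13]. The operator $\mathcal D_0\zeta\equiv\mathcal Bu_\zeta$ is also a wave operator.

Let $\|u(t)\|=\|\dot u\|_2+\|u\|_{W^1}+\|\delta\Phi\|_2$. Because of (A2), the usual energy estimate for the normal field $n$ gives
$$
\|u(t)\|\le Me^{\lambda|t|}\Big(\|u(0)\|+\Big|\int_0^t\|\mathcal Du\|_2\,ds\Big|\Big), \tag{8}
$$
with constants $M,\lambda>0$ which do not depend on $m$.

Let $\mathcal Y$ be the space of finite-energy solutions in the wave gauge. The gauge condition determines $\dot\nu$, so the map $u\mapsto(v,\nu)|_{t=0}$ is an isomorphism $\mathcal Y\to\mathcal C\times W^1$.

The elements with $v\in\mathcal G$ are precisely the $u_\zeta$ with $\mathcal D_0\zeta=0$ and $(\zeta,\dot\zeta)|_{t=0}\in W^2\times W^1$. This is because $\zeta$ can be chosen to match $v$, and then $\dot\zeta$ to match $\nu$. These elements form the closure of those with compactly supported parameters, and hence an invariant subspace. Time translation therefore induces a strongly continuous group on $\mathcal R$:
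$$
U(t)=e^{-itH},\qquad\|U(t)\|\le Me^{\lambda|t|}, \tag{9}
$$
after enlarging $M$ if necessary. This defines $H$.

Solutions which are smooth in $t$, with values in the energy space, are dense in $\mathcal Y$ by averaging over time. For them, Eq. (3) yields
$$
\frac{d}{dt}\mathcal E(v)={\rm Re}\langle\dot v,J^{-1}\dot v\rangle-{\rm Re}\langle C\dot v,\nu\rangle=0 .
$$
Thus $U(t)$ preserves $\mathcal E$.

### D. The energy estimate

Let $v\in\mathcal C_m$ satisfy $\Gamma v=0$. By Eq. (4), the Hamilton constraint becomes
$$
\Delta\,{\rm tr}\,h=O(r^{-2})(\mathbf p,\nabla\mathbf q,\varphi)+O(r^{-3})\mathbf q .
$$
Multiplying by the complex conjugate of ${\rm tr}\,h$ and integrating gives $\|\nabla{\rm tr}\,h\|_2^2=O(\|v\||v|_w)$. The same bound then holds for $\|{\rm div}\,h\|_2^2$. All terms of $\varepsilon$ which are not manifestly positive thus vanish or belong to the error in Eq. (5).

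Next we insert Eq. (2). The term $\Omega\langle\mathbf p,\nabla_\psi\mathbf q\rangle$ contributes $O\big((1+|m|)\|v\||v|_w\big)$.

Inside a large ball, the terms with an undifferentiated $\varphi$ also belong to the error. What remains there is positive definite in $(\mathbf p,\nabla\mathbf q)$, because $|\beta_0|<\alpha$. Outside the ball, the integrand is a small perturbation of
$$
|p|^2+\tfrac14|\nabla h|^2+\tfrac12\Big(|e|^2+|\nabla a|^2+|\nabla\varphi|^2+|\varpi-T\varphi|^2+\langle\varphi,(\mu^2+T^2)\varphi\rangle\Big),
$$
which is positive definite by (A3). With Hardy's inequality we arrive at
$$
\mathcal E(v)\ge c_0\|v\|^2-c_1(1+|m|)^2|v|_w^2 , \tag{10}
$$
where $c_0,c_1>0$ do not depend on $m$.

For $\delta>0$, the region $r>1/\delta$ contributes $O(\delta)\|v\|$ to $|v|_w$. Cover the region $r\le1/\delta$ by $O(\delta^{-6})$ coordinate cubes of side $\delta$, with bounded overlap, and require the mean of $\mathbf q$ to vanish on each cube. Poincaré's inequality then gives $|v|_w=O(\delta)\|v\|$. If $\delta$ is a small multiple of $(1+|m|)^{-1}$, Eq. (10) yields $\mathcal E(v)\ge\frac12c_0\|v\|^2$.

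The gauge $\Gamma v=0$ can be reached on a subspace of $\mathcal C_m$ of codimension at most $\dim{\rm coker}\,\Gamma G$. We conclude that $\mathcal E$ is uniformly positive on a closed subspace of $\mathcal R_m$ of codimension $O((1+|m|)^6)$.

The $\mathcal E$-orthogonal complement of that subspace has finite dimension. Hence the null space $\mathcal N_m$ of $\mathcal E$ in $\mathcal R_m$ is finite-dimensional, and
$$
\mathcal P_m=\mathcal R_m/\mathcal N_m
$$
is a *Pontryagin space*: its inner product $\mathcal E$ is complete and non-degenerate, with finitely many negative squares. Their number satisfies
$$
\kappa_m\le{\rm const}\,(1+|m|)^6 . \tag{11}
$$
On $\mathcal P_m$ the adjoint of $U(t)$ is $U(-t)$. Since the adjoint group is generated by the adjoint operator, $H$ is self-adjoint.

### E. The mode solutions

A *mode* is a smooth solution $e^{-i\omega t}\hat u$ of the linearized equations, such that $\hat u$ and all its derivatives are square integrable. It is *trivial* if its data lie in $\mathcal G$.

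A mode can be brought into the wave gauge by solving $\mathcal D_0\zeta=\mathcal Bu$ with zero data. A non-trivial mode therefore defines an eigenvector of $H$ in $\mathcal R$.

Conversely, take an eigenvector in $\mathcal R_m$ with $\omega\ne0$. After averaging over time, it has a representative $u\in\mathcal Y$ with $\dot u+i\omega u=u_\zeta$, where $\dot\zeta$ is a finite-energy solution of $\mathcal D_0\dot\zeta=0$. Replace $(u,\zeta)$ by a further time average of $(\ddot u,\ddot\zeta)$. For a suitable averaging function, this multiplies the eigenvector by a non-zero constant.

Now all time derivatives of $u$ and $\zeta$ lie in $H^1(\Sigma)$. By the ellipticity noted in Section II A, all their derivatives lie in $L^2$. With $\eta(t)=\int_0^te^{-i\omega(t-s)}\zeta(s)\,ds$, the field $u-u_\eta$ is a mode representing the eigenvector.

It remains to show that no growing mode is lost in passing to $\mathcal P_m$. Let $v$ represent an element of $\mathcal N_m$. By Eq. (7), $\mathbb Ev=-C^\dagger\nu$ for some $\nu\in W^1$ in the same sector. Thus $(v,\nu)$ defines a time-independent solution $u$.

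Solve $\mathcal D_0\zeta=\mathcal Bu$ with zero data. The source lies in $L^2$ and is time-independent, so $\dot\zeta$ is a finite-energy solution of the homogeneous equation. By ellipticity, $\zeta(t)\in W^2$. The solution $u-u_\zeta\in\mathcal Y$ has data $v-G\zeta(t)$ at time $t$. Therefore $H=0$ on $\mathcal N_m$, and the root subspaces for $\omega\neq0$ are the same in $\mathcal R_m$ and $\mathcal P_m$.

We now use Pontryagin's theorem [10]: *a self-adjoint operator in a space with $\kappa$ negative squares has a $\kappa$-dimensional, non-positive invariant subspace in its domain, on which all eigenvalues satisfy* ${\rm Im}\,\omega\ge0$.

Let $\mathcal L_m\subset\mathcal P_m$ be such a subspace. A root subspace with ${\rm Im}\,\omega>0$ is neutral, and it is orthogonal to $\mathcal L_m$ because $\bar\omega$ is not an eigenvalue there. A non-positive subspace has dimension at most $\kappa_m$, so this root subspace is contained in $\mathcal L_m$.

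### F. Summary

*Assume (A1)–(A4). In each sector, the linearized EYMH equations, modulo gauge transformations and a finite-dimensional space of stationary solutions, take the form (1). The operator $H$ is self-adjoint in the Pontryagin space defined by the canonical energy. The number of negative squares obeys Eq. (11), and*
$$
\kappa_m=n_m+n_m^0 . \tag{12}
$$
*Here $n_m$ is the number of exponentially growing modes, and $n_m^0$ is the number of real eigenvalues of $H$ on $\mathcal L_m$. Both are counted with algebraic multiplicity.*

If $\kappa_m=0$, the evolution is unitary in a Hilbert space. In case (a), no spatial symmetry is needed and the total number of growing modes is finite.

## III. STATIC BACKGROUNDS

Suppose that $\beta$, $A_t$ and $T$ vanish. The time reflection $\mathbf p\mapsto-\mathbf p$ then preserves $\mathcal E$ and anticommutes with $H$. The odd part of $\mathcal R$ consists of the momenta. These are the variables of Ref. [2], now taken modulo reparametrizations of time.

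Such a reparametrization changes ${\rm tr}\,p$ by $-2\Delta f$ plus a multiple of $f$. The multiple is fixed by the fact that $f=\alpha$ leaves the background unchanged. The change is therefore
$$
-2\Big(\Delta-\frac{\Delta\alpha}{\alpha}\Big)f=-\frac2\alpha\nabla^k\Big(\alpha^2\nabla_k\frac f\alpha\Big). \tag{13}
$$
A square integrable solution of the homogeneous equation tends to zero at infinity. It vanishes by the maximum principle, applied to $f/\alpha$. Hence the Fredholm operator (13) maps $W^2$ onto $L^2$.

Since $R_{00}=\Delta\alpha/\alpha$, this is the operator of the lapse equation in Ref. [2]. That equation is thus solvable without any energy condition.

Every odd class now has a representative with ${\rm tr}\,p=0$, for which
$$
\mathcal E(v)=\int_\Sigma\alpha\big(|p|^2+\tfrac12|e|^2+\tfrac12|\varpi|^2\big).
$$
The odd part is therefore a Hilbert space, and $H^2$ is self-adjoint on it. The symmetric wave equation $(\partial_t^2+H^2)v=0$ of Ref. [2] holds there with no residual gauge freedom. For vacuum black holes and fluid stars, the corresponding positivity was proved in Refs. [4].

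Split an eigenvector with $\omega\ne0$ into its even and odd parts, so that $Hv^\pm=\omega v^\mp$. Then $\omega^2$ is real. If $\omega$ is real, self-adjointness gives $\mathcal E(v^+)=\mathcal E(v^-)>0$. In the static case, only $\omega=0$ can contribute to $n^0_m$.

## IV. THE WAVE EQUATION FOR THE CURVATURE

We return to stationary backgrounds. Our aim is to show that the real eigenvalues of $H$ are bounded uniformly in $m$.

The wave gauge is not suited to this purpose, since it admits radiating gauge modes. Following the curvature-based point of view of Ref. [2], we use instead a temporal gauge for the frame and the connections (compare Ref. [14]). At high frequency this gauge can be reached *algebraically*.

### A. Gauge-invariant quantities

Consider the fibre product of the orthonormal frame bundle and the gauge bundle. The soldering form, the Levi-Civita connection and the gauge connection together form a coframe $\theta$ on this space. The structure equations read
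$$
d\theta(Y,Y')=\Lambda(\theta Y,\theta Y').
$$
The bilinear map $\Lambda$ depends affinely on the frame components $R_{abcd}$ and $F_{ab}$. The lift of $\xi$ satisfies $\pounds_\xi\theta=0$.

A mode defines a perturbation $\delta\theta$, with the tetrad perturbed by $\frac12\delta g$. Diffeomorphisms, Lorentz transformations and gauge transformations act by $\delta\theta\mapsto\delta\theta+\pounds_Z\theta$, where $Z$ is an invariant vector field on the bundle.

Let $B=-\Lambda(\theta\xi,\cdot)$. Since $d(\theta\xi)=-i_\xi d\theta$, we have $Z(\theta\xi)=B\,\theta Z$. For $[\xi,Z]=-i\omega Z$ it follows that
$$
(\pounds_Z\theta)(\xi)=Z(\theta\xi)+\theta[\xi,Z]=(B-i\omega)\,\theta Z . \tag{14}
$$

We measure norms in frames adapted to $n$. By (A2), $B$ and its derivatives are bounded. Put
$$
\omega_*=1+\sup\|B\|+\|T\|+\|\mu\| .
$$
For $|\omega|>\omega_*$, Eq. (14) shows that there is exactly one $Z$ of frequency $\omega$ which achieves
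$$
\delta\theta(\xi)=0 . \tag{15}
$$
This $Z$ is a pointwise linear function of the mode and its first derivatives. It is square integrable together with all its derivatives. All perturbations in the gauge (15) are thus local gauge-invariant quantities.

In this gauge, $-i\omega\,\delta\theta=\pounds_\xi\delta\theta=i_\xi d\,\delta\theta$. Varying the structure equations gives
$$
(B-i\omega)\,\delta\theta(Y)=\delta\Lambda(\theta\xi,\theta Y). \tag{16}
$$
Hence $\delta\theta$ is a pointwise linear function of $\delta R_{abcd}$ and $\delta F_{ab}$. The coefficients and their derivatives are bounded. This is the gravitational analogue of the relation $\delta A=\delta E/i\omega$ in electrodynamics.

### B. The linearized equations

Collect the frame components of the curvatures and of the Higgs field in
$$
S=(R,\ F,\ DF,\ \Phi,\ D\Phi,\ DD\Phi).
$$
The field equations and the Bianchi identities give, schematically,
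$$
\begin{aligned}
\Box R&=R*R+DD\,{\rm Ric},& {\rm Ric}&=F*F+D\Phi*D\Phi+V,\\
\Box F&=R*F+F*F+D(\Phi*D\Phi),& \Box\Phi&=V'(\Phi).
\end{aligned}
$$
Differentiate the equation for $F$ once and the equation for $\Phi$ twice, and commute derivatives. The highest derivatives which occur on the right are $DR$, $DDF$ and $DDD\Phi$, all of which are components of $DS$. We obtain the closed system
$$
\eta^{ab}D_aD_bS=\mu^2S+\mathcal F(S,DS). \tag{17}
$$
Here $\mu^2$ acts only on the Higgs components, and $\mathcal F$ vanishes to second order at the origin.

Let $w=\delta S$ in the gauge (15). The $D_a$ are vector fields dual to $\theta$. Their variation therefore contributes $\delta\theta$ and $D\delta\theta$ to the linearization of Eq. (17), multiplied by the background $S$ or its derivatives. These factors are $O(r^{-2})$, and so are the derivatives of $\mathcal F$ at the background.

Eliminating $\delta\theta$ by Eq. (16) leaves a closed wave equation for $w$. Since time derivatives of $w$ are algebraic, it implies
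$$
|\Box w-\mu^2w|\le{\rm const}\;r^{-2}\big(|w|+|\nabla w|\big). \tag{18}
$$

Now let $\omega$ be real, with $|\omega|>\omega_*$. The matrices $T$ and $\mu^2$ commute and can be diagonalized together. Each component $w_j$ then has a frequency $\omega_j$ with $|\omega_j-\omega|\le\|T\|$, and a mass $\mu_j$ with $\mu_j^2<\omega_j^2$. In the end, $g^{ti}$ and the connection coefficients are $O(r^{-2})$. Equation (18) becomes
$$
\big|g^{ik}\partial_i\partial_kw_j+(\alpha^{-2}\omega_j^2-\mu_j^2)w_j\big|\le{\rm const}\;r^{-2}\big(|w|+|\partial w|\big).
$$
As $w\in H^1$, Appendix A shows that $w=0$ for large $r$.

In each sector, Eq. (18) is a system of differential inequalities on $\Sigma$ with one and the same real, scalar, elliptic principal part. For such systems, a solution which vanishes on an open set vanishes on the whole connected manifold [15]. Thus $w=0$. By Eq. (16), $\delta\theta=0$ as well, and the mode is trivial.

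### C. Summary

*Under (A1)–(A4), every real eigenvalue of $H$ on $\mathcal P_m$ satisfies $|\omega|\le\omega_*$. The constant $\omega_*$ does not depend on $m$.*

## V. THE ERGOREGION INSTABILITY

Assume now (A4b), and suppose that $\xi$ is spacelike somewhere. Negative energy is not enough for an instability, since it might be accounted for by the term $n_m^0$ in Eq. (12). We exclude this by showing that $H$ has eigenvalues of order $m$ on $\mathcal L_m$.

### A. Wave packets of negative energy

The use of short waves to obtain negative energy goes back to Refs. [5,7].

Free orbits of the circle action are dense, so we may choose a point $x_0$ of the ergoregion on a free orbit. At $x_0$ there is a null covector $k$ with
$$
k(\xi)\,k(n)<0 . \tag{19}
$$
Since $\xi+\Omega\psi$ is timelike and future-directed, $k(\xi)+\Omega k(\psi)$ has the sign of $k(n)$. Thus $k(\psi)\ne0$. We normalize $k(\psi)=1$ and put $c=-k(\xi)\neq0$.

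Near the orbit of $x_0$ we choose three objects:

- a phase $\Theta$, defined modulo $2\pi$, with $\psi(\Theta)=1$ and $d\Theta=k|_\Sigma$ at $x_0$;
- an invariant, symmetric, trace-free spatial tensor $\epsilon$ of unit norm, with $\epsilon_{ij}\nabla^j\Theta=0$;
- an invariant cut-off function $\chi_\varrho$ with $\|\chi_\varrho\|_2=1$, supported within distance $\varrho$ of the orbit.

Extend $\epsilon$ to space-time by $\epsilon_{\mu\nu}n^\nu=0$, and define $u_m$ by
$$
\delta g=m^{-1}\chi_\varrho\,\epsilon\,e^{im(\Theta-ct)},\qquad\delta A=0,\qquad\delta\Phi=0 .
$$
Below, $m\to+\infty$. The constants in $O_\varrho$ may depend on $\varrho$, while those in $O$ may not.

The covector $d\Theta-c\,dt$ is null up to $O(\varrho)$ on the support, and $\epsilon$ is transverse and trace-free. Therefore
$$
\|\mathcal Du_m\|_2=O(\varrho m)+O_\varrho(1),\qquad\|\mathcal Bu_m\|_2=O_\varrho(m^{-1}). \tag{20}
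$$

Let $v_m$ be the ADM data of $u_m$. To leading order, $p=\frac i2k(n)\chi_\varrho\epsilon\,e^{im\Theta}$. In Eq. (4) the terms of order $m$ cancel, so $Cv_m$ is $e^{im\Theta}$ times an amplitude of size $O_\varrho(1)$. A partial integration along $\psi$ gives $\|Cv_m\|_{W^{-1}}=O_\varrho(m^{-1})$.

By Eqs. (7) and (20), there is an exact solution in $\mathcal Y$ whose Cauchy data differ from those of $u_m$ by $O_\varrho(m^{-1})$. Projecting onto the sector $m$, we obtain a class $y_m\in\mathcal R_m$. Using $|d\Theta|^2=k(n)^2$ at $x_0$ and $\xi=\alpha n+\beta$ in Eq. (5), we find
$$
\mathcal E(y_m)=\tfrac12k(n)k(\xi)+O(\varrho)+O_\varrho(m^{-1}),\qquad\|y_m\|=O(1)+O_\varrho(m^{-1}). \tag{21}
$$
The leading term of the energy is negative by Eq. (19).

Put $\sigma=cm$. Equations (8) and (20) give, for $t\ge0$,
$$
\|e^{i\sigma t}U(t)y_m-y_m\|\le e^{\lambda t}\big[\,t\,O(\varrho m)+t\,O_\varrho(1)+O_\varrho(m^{-1})\big].
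$$
Multiply the vector on the left by $me^{-mt}$ and integrate over $t>0$. With $Y(z)=(z-\sigma)/(z-\sigma-im)$, the result is
$$
\|Y(H)y_m\|=O(\varrho)+O_\varrho(m^{-1}). \tag{22}
$$

### B. The location of the eigenvalues

We claim that, for every $\delta\in(0,1)$ and all large $m$, the operator $H$ has an eigenvalue on $\mathcal L_m$ with $|{\rm Re}\,\omega-\sigma|\le\delta m$.

The idea is to make $y_m$ orthogonal to $\mathcal L_m$ by applying a Blaschke product of $H$. Related complex-analytic arguments lead from quasimodes to resonances in scattering theory [16].

We use the following theorem [17]. Let $e^{-itH}$ be a group on a Hilbert space which satisfies Eq. (9), and let $b>\lambda$. Then the rational functional calculus of $H$ extends multiplicatively to the bounded holomorphic functions on the strip $|{\rm Im}\,z|<b$, and
$$
\|f(H)\|\le c_2\sup|f| . \tag{23}
$$
The constant $c_2$ depends only on $M$, $\lambda$ and $b$. We apply this on $\mathcal R_m$, with $b=\lambda+1$.

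Suppose the claim fails for arbitrarily large $m$. Let $z_1,\dots,z_{\kappa_m}$ be the eigenvalues on $\mathcal L_m$, repeated according to multiplicity. They satisfy $0\le{\rm Im}\,z_j\le\lambda$ and $|{\rm Re}\,z_j-\sigma|>\delta m$. With $\tau=\pi/4b$, define
$$
f(z)=\prod_jf_j(z),\qquad f_j(z)=e^{i\gamma_j}\,\frac{\sinh\tau(z-\bar z_j)}{\cosh\tau(z-z_j)} .
$$
In the strip,
$$
1-|f_j|^2=\frac{\cos(2\tau\,{\rm Im}\,z)\cos(2\tau\,{\rm Im}\,z_j)}{|\cosh\tau(z-z_j)|^2}>0 ,
$$
so $|f|\le1$.

Each factor tends exponentially fast to a constant of modulus one at either end of the strip. We choose $\gamma_j$ so that the limit is $1$ on the side of $z_j$ where $\sigma$ lies. The polynomial bound (11) then gives
$$
|f(z)-1|\le{\rm const}\;m^6e^{-\tau\delta m}\qquad\text{for }|{\rm Re}\,z-\sigma|\le\delta m/2 . \tag{24}
$$

The function $\tilde f=(f-f(\sigma))/Y$ is holomorphic in the strip for large $m$. Outside the rectangle in Eq. (24), it is bounded by $2(1+2/\delta)$. Inside, it tends to zero uniformly. This follows from Eq. (24), together with the maximum principle on the disc $|z-\sigma|\le1$.

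Since $f=f(\sigma)+\tilde fY$, Eqs. (22) and (23) yield
$$
\|f(H)y_m-y_m\|=O(\varrho/\delta)+o(1)\qquad(m\to\infty).
$$
We first fix $\varrho$ sufficiently small and then take $m$ large. By Eq. (21),
$$
\mathcal E\big(f(H)y_m\big)<0 . \tag{25}
$$

On the other hand, $f$ vanishes at the points $\bar z_j$ with the appropriate multiplicities. We can therefore write
$$
f(z)=\prod_j(z-\bar z_j)\;(z-2ib)^{-\kappa_m}\,\hat f(z),
$$
where $\hat f$ is bounded and holomorphic in the strip. Thus $f(H)y_m=\prod_j(H-\bar z_j)\,x$, with $x$ in the domain of $H^{\kappa_m}$. For $l\in\mathcal L_m$, self-adjointness and the Cayley-Hamilton theorem give
$$
\mathcal E\big(l,f(H)y_m\big)=\mathcal E\Big(\prod_j(H-z_j)\,l,\;x\Big)=0 .
$$
In view of Eq. (25), $\mathcal L_m$ and $f(H)y_m$ span a non-positive subspace of $\mathcal P_m$ of dimension $\kappa_m+1$. This is impossible, and the claim is proved.

Now take $\delta<|c|$. For large $m$, the eigenvalue just found has $|\omega|>\omega_*$, so it is not real by Section IV. It belongs to $\mathcal L_m$, and hence ${\rm Im}\,\omega>0$. By Section II E it is the frequency of a non-trivial mode.

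This mode is not pure gauge, even if no fall-off is required of the gauge parameter. Suppose it equals $u_\zeta$, where $\zeta$ may be taken in the sector $m$. Then $\dot\zeta+i\omega\zeta$ is an infinitesimal symmetry of the background with azimuthal number $m$. The symmetries form a finite-dimensional space, so this quantity vanishes for large $m$. Equation (14) then expresses $\zeta$ pointwise in terms of the mode and its first derivatives. The mode would therefore be trivial.

Finally, condition (19) defines an open set of null directions at $x_0$. The ratio $-k(\xi)/k(\psi)$ is nowhere locally constant on this set, because $\xi$ and $\psi$ are linearly independent. The admissible values of $c$ thus contain an interval. Applying the claim to any finite number of them shows that $n_m\to\infty$.

### C. Summary

*Let a solution of the EYMH equations satisfy (A1)–(A3) and (A4b), and let $\xi$ be spacelike somewhere. For every sufficiently large $m$, the coupled linearized equations have a smooth, square integrable solution with azimuthal number $m$ and time dependence $e^{-i\omega_mt}$, where*
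$$
{\rm Im}\,\omega_m>0 .
$$
*This solution is not pure gauge. For any null covector $k$ which satisfies Eq. (19) at a point of a free orbit, the modes can be chosen such that*
$$
\frac{{\rm Re}\,\omega_m}{m}\longrightarrow-\frac{k(\xi)}{k(\psi)} .
$$
*The number $n_m$ of growing modes is finite for each $m$ and tends to infinity with $m$.*

## VI. CONCLUSION

We have extended the self-adjoint formulation of gravitational perturbation theory to stationary, horizonless EYMH backgrounds, including non-axisymmetric perturbations of rotating configurations. The energy becomes indefinite, but Eq. (12) accounts for all its negative squares. For the static backgrounds in this class, the formulation of Ref. [2] is recovered, with genuine self-adjointness and without residual gauge freedom.

As an application, we have proved that an ergoregion makes the coupled equations exponentially unstable. This holds for every boson star satisfying our hypotheses, whatever its self-interaction. The background need not be circular or analytic.

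Several questions remain. Horizons, perfect fluids, long-range gauge charges and non-zero Higgs vacua are not covered, whereas the formal static equations of Ref. [2] allow for them. We have not excluded real eigenvalues of non-positive type with $|\omega|\le\omega_*$, and we have no lower bound on the growth rates. The existence of the backgrounds is a hypothesis here; for boson stars with ergoregions we rely on the numerical solutions of Refs. [1].

## APPENDIX A: A UNIQUENESS THEOREM AT INFINITY

We adapt Kato's monotonicity method [18] to systems.

*Let $\gamma^{ik}=\delta^{ik}+O(r^{-1})$ be a metric on an exterior region of $\mathbb R^3$. Let $Q={\rm diag}(k_j^2)+O(r^{-1})$ be a real diagonal matrix with all $k_j>0$. Assume that each derivative of the error terms gains a factor $1/r$. If a smooth vector-valued function $w\in H^1$ satisfies*
$$
|\gamma^{ik}\partial_i\partial_kw+Qw|\le{\rm const}\;r^{-2}(|w|+|\partial w|),
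$$
*then $w=0$ for large $r$.*

Dividing by $\gamma^{rr}$ preserves the hypotheses and makes $|dr|=1$. Transport angular coordinates along the gradient of $r$. The metric becomes $dr^2+\gamma_r$, with $\gamma_r'=(2/r+O(r^{-2}))\gamma_r$.

From now on, $\nabla$ and $\Delta_r$ refer to the spheres. Norms are taken with $r^{-2}$ times their area element, a measure whose logarithmic derivative is $O(r^{-2})$. The function $y=rw$ satisfies
$$
|y''+\Delta_ry+Qy|\le{\rm const}\;r^{-2}(|y|+|y'|+|\nabla y|),
$$
and $\|y\|^2+\|y'\|^2+\|\nabla y\|^2$ is integrable in $r$.

For $\ell\ge0$, put
$$
\rho=\ell r^{-3/4},\qquad z=e^{4\ell r^{1/4}}y,\qquad W=\rho^2-\rho\,r^{-7/12}.
$$
Then $z''+\Delta_rz+(Q+W)z=2\rho z'+\mathsf f$, where
$$
|\mathsf f|\le{\rm const}\,\big[\rho\,r^{-7/12}|z|+r^{-2}(|z|+|z'|+|\nabla z|)\big].
$$
The functional $I_\ell=\|z'\|^2-\|\nabla z\|^2+\langle z,(Q+W)z\rangle$ obeys
$$
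\begin{aligned}
r^{-s}(r^sI_\ell)'={}&\Big(4\rho+\frac sr\Big)\|z'\|^2+\frac{2-s}r\|\nabla z\|^2\\
&+\frac1r\Big\langle z,\Big[sQ+\big(s-\tfrac32\big)\rho^2-\big(s-\tfrac43\big)\rho\,r^{-7/12}\Big]z\Big\rangle\\
&+2\,{\rm Re}\langle z',\mathsf f\rangle+O(r^{-2})\big(\|z'\|^2+\|\nabla z\|^2+(1+\rho^2)\|z\|^2\big).
\end{aligned} \tag{A.1}
$$

Take either $\ell=0$ and $s=1$, or any $\ell$ and $s=7/4$. For large $r$, the first two lines exceed a positive multiple of
$$
(\rho+r^{-1})\|z'\|^2+r^{-1}\|\nabla z\|^2+r^{-1}(1+\rho^2)\|z\|^2 .
$$
This expression dominates $\rho\,r^{-1/2}\|z'\|\|z\|$. Since $7/12>1/2$, the third line of Eq. (A.1) is absorbed for $r\ge r_1$, where $r_1$ does not depend on $\ell$. Thus $rI_0$ and $r^{7/4}I_\ell$ are non-decreasing for $r\ge r_1$. As $I_0$ is integrable, it follows that $I_0\le0$ there.

Directly from the definitions,
$$
e^{-8\ell r^{1/4}}I_\ell=I_0+2\rho\,{\rm Re}\langle y',y\rangle+(2\rho^2-\rho\,r^{-7/12})\|y\|^2 . \tag{A.2}
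$$
Suppose $\|y(r_2)\|\neq0$ for some $r_2\ge r_1$. By Eq. (A.2), $I_\ell(r_2)>0$ for some large $\ell$. Hence $I_\ell>0$ for all $r\ge r_2$. Using $I_0\le0$ in Eq. (A.2), we obtain
$$
2\,{\rm Re}\langle y',y\rangle>\big(r^{-7/12}-2\ell r^{-3/4}\big)\|y\|^2 .
$$
But $(\|y\|^2)'=2\,{\rm Re}\langle y',y\rangle+O(r^{-2})\|y\|^2$. So $\|y\|$ is strictly increasing for large $r$, which contradicts its square integrability. Therefore $w=0$ for $r\ge r_1$.

## REFERENCES

[1] B. Kleihaus, J. Kunz, M. List and I. Schaffer, arXiv:0712.3742; P. Grandclément, C. Somé and E. Gourgoulhon, arXiv:1405.4837.

[2] O. Sarbach, M. Heusler and O. Brodbeck, arXiv:gr-qc/0010067; O. Brodbeck, M. Heusler and O. Sarbach, arXiv:gr-qc/9906090.

[3] J. L. Friedman, Commun. Math. Phys. **62**, 247 (1978); S. Hollands and R. M. Wald, Commun. Math. Phys. **321**, 629 (2013).

[4] K. Prabhu and R. M. Wald, arXiv:1501.02522; K. Prabhu, J. S. Schiffrin and R. M. Wald, arXiv:1606.00859.

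[5] J. L. Friedman, Commun. Math. Phys. **63**, 243 (1978).

[6] G. Moschidis, Commun. Math. Phys. **358**, 437 (2018).

[7] S. R. Green, S. Hollands, A. Ishibashi and R. M. Wald, Class. Quantum Grav. **33**, 125022 (2016).

[8] V. Cardoso, P. Pani, M. Cadoni and M. Cavaglià, Phys. Rev. D **77**, 124044 (2008); N. Siemonsen, arXiv:2510.07468.

[9] H. Xia, H.-B. Li, E. Zhou and R.-X. Xu, arXiv:2611.16836.

[10] L. S. Pontryagin, Izv. Akad. Nauk SSSR Ser. Mat. **8**, 243 (1944); J. Bognár, *Indefinite Inner Product Spaces* (Springer, 1974).

[11] C. Gérard, Ann. Henri Poincaré **13**, 883 (2012); Z. Lin and C. Zeng, Mem. Amer. Math. Soc. **275**, no. 1347 (2022).

[12] R. Bartnik, Commun. Pure Appl. Math. **39**, 661 (1986).

[13] Y. Choquet-Bruhat, *General Relativity and the Einstein Equations* (Oxford University Press, 2009).

[14] H. Friedrich, Class. Quantum Grav. **13**, 1451 (1996).

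[15] N. Aronszajn, J. Math. Pures Appl. **36**, 235 (1957).

[16] S.-H. Tang and M. Zworski, Math. Res. Lett. **5**, 261 (1998); P. Stefanov, Duke Math. J. **99**, 75 (1999).

[17] K. Boyadzhiev and R. deLaubenfels, Proc. Amer. Math. Soc. **120**, 127 (1994); M. Haase, J. Operator Theory **52**, 21 (2004).

[18] T. Kato, Commun. Pure Appl. Math. **12**, 403 (1959).
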